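# Bressoud's generalized Borwein conjecture holds for all large $K$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1996 Bressoud conjectured that certain alternating sums $G(N,M;\alpha,\beta,K)$ of Gaussian polynomials have nonnegative coefficients. We prove the conjecture for every $K$ larger than an absolute constant, with no further restriction on $N,M,\alpha,\beta$. A separate elementary argument proves, for every $K$, explicit two-dimensional ranges of fractional $(\alpha,\beta)$.

## 1. Introduction

Write $(x;q)_n=\prod_{i=0}^{n-1}(1-xq^i)$. Put
$$[A,B]=\frac{(q;q)_{A+B}}{(q;q)_A(q;q)_B}$$
for integers $A,B\ge0$, and $[A,B]=0$ otherwise. Write $P\succeq0$ if $P$ has nonnegative coefficients. Bressoud [9] introduced
$$G(N,M;\alpha,\beta,K)=\sum_{j\in\mathbb Z}(-1)^jq^{Kj((\alpha+\beta)j+\alpha-\beta)/2}\,[N-Kj,M+Kj].$$

**Conjecture** (Bressoud [9, Conjecture 6]). *Let $K$ be a positive integer and let $N,M,\alpha K,\beta K$ be nonnegative integers such that $1\le\alpha+\beta\le2K-1$ (strictly if $K=2$) and $\beta-K\le N-M\le K-\alpha$. Then $G(N,M;\alpha,\beta,K)\succeq0$.*

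### Previous results

For integral $\alpha,\beta$, the conjecture follows from the hook-difference theorem of Andrews, Baxter, Bressoud, Burge, Forrester and Viennot [3]. The known fractional cases form special families.

- Ismail, Kim and Stanton [11] treated $\alpha+\beta=K$ and $\alpha=(K-N+M\pm1)/2$, with $N+M$ even.
- Warnaar [15] proved, among other results, that $G(M,M;u,u+1/K,K)\succeq0$ for coprime $0<u<K$.
- Positivity-preserving transformations give further families. See Warnaar [16], Berkovich–Warnaar [8], Berkovich [4, 5] and Berkovich–Dhar [6, 7].
- Three cases with $K=\alpha+\beta=3$ form Borwein's first conjecture [1]. It was proved by Wang [13], and again by Wang and Krattenthaler [14], using saddle points and computer verification.

Borwein's other sign conjectures, treated in [14] and in Ma's recent preprint [12], concern different polynomials. To our knowledge, Bressoud's conjecture was not known in full for any infinite set of $K$.

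### New results

**Theorem 1.** *There is an effectively computable absolute constant $K_0$ such that Bressoud's conjecture holds for all $K\ge K_0$ and all $N,M,\alpha,\beta$ that it allows.*

In particular, we obtain the analogue of Borwein's sign pattern predicted in [9, 11], for all large odd moduli.

**Corollary 2.** *Let $K\ge K_0$ be odd, and let $0<r<K$ be coprime to $K$. If $m\equiv\nu r\pmod K$ with $|\nu|<K/2$, then for every $n\geq 0$*
$$(-1)^\nu\,[q^m]\,(q^r;q^K)_n(q^{K-r};q^K)_n\ge0 .$$

The next theorem has no size restriction on $K$. Given positive integers $u,v$, put
$$S(x,y)=\{vi+uk:\ i,k\in\mathbb Z,\ 0\le i\le x,\ 0\le k\le y\}.$$
Call an integer $d$ *small* if $|d|$ is not of the form $us+vt$ with integers $s,t\ge1$.

**Theorem 3.** *Let $K=u+v$ and $N,M\geq0$. Suppose $N-M=x+y$ with integers $|x|\le u$ and $|y|\le v$. Suppose that $K(\alpha+\beta-2u)$ is small and that*
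$$\alpha K\in u(u-x)+S(u-x,v-y),\qquad \beta K\in u(u+x)+S(u+x,v+y).$$
*Then $G(N,M;\alpha,\beta,K)\succeq0$.*

*In particular, if $0<u<K$ are coprime, then $G(M,M;\alpha,\beta,K)\succeq0$ for all $\alpha,\beta\in\frac1K\mathbb Z$ with*
$$|\alpha-u|<1,\qquad|\beta-u|<1,\qquad|\alpha+\beta-2u|<1 .$$

Warnaar's theorem quoted above is one point of this hexagon.

We have not computed $K_0$, and our proof would give a very large value. For $K<K_0$ the full conjecture remains open.

### Method

As in [13, 14], we extract each coefficient on its own circle. However, we never find the asymptotics of $G$. We show instead that, near the saddle point of $[N,M]$, the quotient $G/[N,M]$ is essentially a positive combination of zero-free functions of moderate size. By Harnack's inequality, each such function contributes either a positive amount or a negligible one (Section 3).

The main source of these combinations is an exact, subtraction-free expansion in base $q^K$ (Section 5). It is in the spirit of the Bailey chain, of Andrews' formulas for $K=3$ in [1], and of the base changes in [8]. Sections 6 and 7 treat the remaining coefficients. Section 8 proves Theorem 3.

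We use the $q$-binomial theorem, the $q$-Vandermonde sum and Jacobi's triple product identity freely [2]. We also use the finite triple product
$$\sum_j(-1)^jq^{\binom j2}x^j[k-j,l+j]=(x;q)_k(q/x;q)_l.\tag{1}$$

## 2. Reduction to a range of coefficients

Put
$$a=\alpha K,\quad b=\beta K,\quad L=N+M,\quad h=K-N+M,\quad h'=2K-h,\quad E(j)=\tbinom{j+1}2 .$$
Then
$$G=G_{N,M}(a,b)=\sum_j(-1)^jq^{aE(j)+bE(-j)}[N-Kj,M+Kj].$$
Call $(N,M,a,b)$ *admissible* if $N,M\ge0$ and
$$0\le a\le Kh,\qquad0\le b\le Kh',\qquad K\le a+b\le2K^2-K.$$
For $K>2$ these are Bressoud's conditions. They imply $|N-M|\le K$.

Let $\xi=(N-M)/2K$ and $x_j=K(j-\xi)$. Then $|\xi|\le\frac12$, $N-Kj=L/2-x_j$, and
$$x_j^2-x_0^2=NM-(N-Kj)(M+Kj)=KhE(j)+Kh'E(-j).\tag{2}$$

Two symmetries preserve admissibility. *Reflection* $j\mapsto-j$ gives $G_{N,M}(a,b)=G_{M,N}(b,a)$. *Duality* $G(q)\mapsto q^{NM}G(1/q)$ replaces $(a,b)$ by $(Kh-a,Kh'-b)$, by (2).

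The following lemma is well known.

**Lemma 4.** *Let $A,B\ge0$, $A'+B'=A+B$ and $A'\le\min(A,B)$. Then $[A,B]-q^m[A',B']\succeq0$ for $0\le m\le AB-A'B'$.*

*Proof.* By chaining inequalities, it suffices to treat
$$f(A,B,m)=[A,B]-q^m[A-1,B+1],\qquad 0\le m\le B-A+1.$$
This equals $1$ if $A=0$, and $0$ if $B=A-1$. In the other cases we may assume $m\le B-A$, since reversing the polynomial exchanges $m$ and $B-A+1-m$. The $q$-Pascal rule gives
$$f(A,B,m)=f(A,B-1,m)+q^Bf(A-1,B,m+1).$$
Induct on $A+B$. ∎

Sections 3–7 prove the following.

**Proposition 5.** *Let $K$ be sufficiently large, and let $(N,M,a,b)$ be admissible with $N,M\ge K$ and $a,b\ge1$. Then $[q^n]G>0$ for $L/8\le n\le NM/2$.*

*Proof of Theorem 1 from Proposition 5.* Fix a large $K$, and take an admissible tuple with $[q^n]G<0$ and $L$ minimal. By duality we may assume $n\le NM/2$.

If $M<K$ or $n<b$, only $j=0,1$ contribute to $[q^n]G$, contradicting Lemma 4. Using reflection as well, we get $N,M\ge K$ and $n\ge\max(a,b)\ge K/2$.

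Suppose $a=0$. If $h=0$, the terms $j$ and $1-j$ cancel, so $G=0$. If $h\ge1$, the $q$-Pascal rule gives
$$G_{N,M}(0,b)=G_{N,M-1}(0,b)+q^MG_{N-1,M}(K,b-K).$$
Both tuples on the right are admissible, contradicting minimality. Thus $a\ge1$, and likewise $b\ge1$.

For $A,B\ge m$, the coefficient $[q^m][A,B]$ does not depend on $A,B$. Also
$$aE(j)+bE(-j)\ge K\tbinom{|j|}2\ge K(|j|-1).$$
So if $\min(N,M)>n+K$, decreasing both $N$ and $M$ by one leaves $[q^n]G$ unchanged. Minimality therefore gives $L\le2n+3K\le8n$. This contradicts Proposition 5. ∎

*Proof of Corollary 2.* Apply (1) in base $q^K$ with $x=q^r$, and split the sum into residue classes modulo $K$. The product becomes
$$\sum_{|\nu|<K/2}(-1)^\nu q^{K\binom\nu2+r\nu}\,G(n-\nu,n+\nu;\alpha_\nu,K-\alpha_\nu,K)\big|_{q\to q^K},\qquad\alpha_\nu=\frac{K-1}2+\nu+\frac rK.$$
The terms with $|\nu|>n$ vanish, and the others satisfy Bressoud's conditions. ∎

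## 3. A positivity criterion

Until the end of Section 7, assume the hypotheses of Proposition 5. The letters $c,C$ denote positive absolute constants, which may change from line to line. All implied constants are absolute and effective. The notation $o(\cdot)$ refers to $K\to\infty$, uniformly in all other parameters.

Write $q=e^{-z}$, $Z(z)=[N,M]$ and $\varphi=\log Z$. On $[0,\infty)$, the function $-\varphi'$ decreases from $NM/2$ to $0$. Choose $\epsilon\ge0$ with $-\varphi'(\epsilon)=n$, and set
$$T=\min(L,1/\epsilon),\qquad\eta=K^{-1/20},\qquad\Delta=TK^{-1/6},\qquad D=\{z:|z-\epsilon|<\eta/T\}.$$
We have $n\le L^2/8$. If $\epsilon>0$, we also have $n\le\sum_{i\ge1}i/(e^{\epsilon i}-1)\le\pi^2/(6\epsilon^2)$. Hence $n\le2T^2$, and so
$$2K\le L\le16T^2,\qquad\log L=o(\Delta),\qquad\Delta=o(\eta^2T).\tag{3}$$
Note also that $N,M\ge L/3$.

We will use the function
$$g(t)=\log\frac{\sinh(t/2)}{t/2}=\sum_{s\ge1}g_st^{2s}.$$
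It is holomorphic for $|t|<2\pi$, and $|g_s|\le1$.

**Lemma 6.** *The function $Z$ has no zeros in $D$. Moreover $\varphi''(\epsilon)\ge cT^3$, and $\varphi'''=O(T^4)$ on $D$.*

*Proof.* If $\epsilon L\le1$, then $|z|L\le2$ on $D$, and $\varphi$ differs from $\sum_{i=1}^N\big(g((M+i)z)-g(iz)\big)$ by a linear function. If $\epsilon L>1$, then $z=\epsilon(1+O(\eta))$ on $D$, and the third derivative of $\log(1-e^{-iz})$ is $O(\epsilon^{-3}e^{-i\epsilon/2})$. In both cases the first and last claims follow.

For $\epsilon>0$,
$$\varphi''(\epsilon)=\epsilon^{-2}\sum_{i=1}^N\big(\chi(\epsilon i)-\chi(\epsilon(M+i))\big),\qquad\chi(t)=\frac{(t/2)^2}{\sinh^2(t/2)}.$$
The function $\chi$ is decreasing, and $-\chi'(t)\ge ct$ on $[0,1]$. So each $i\le T/6$ contributes at least $\epsilon^{-2}(\chi(\epsilon T/6)-\chi(\epsilon T/3))\ge cT^2$. The case $\epsilon=0$ follows by continuity. ∎

**Lemma 7.** *Let $z=\epsilon+\mathrm i\theta$ with $\eta/2T\le|\theta|\le\pi$. Then, for every $j$,*
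$$\big|[N-Kj,M+Kj]\big|\le Z(\epsilon)e^{-c\eta^2T}.$$

*Proof.* Put $t=e^{-\epsilon}$ and $\langle i\rangle=1+t+\dots+t^{i-1}$. Then $\langle i\rangle\asymp\min(i,T)$ for $1\le i\le L+1$. The factors with $i\le T/3$ show that
$$Z(\epsilon)=\prod_{i=1}^N\big(1+t^i\langle M\rangle/\langle i\rangle\big)\ge e^{cT}.$$

Write the polynomial in question, if nonzero, as $[A,B]$ with $0\le A\le B$. Let $[A,B]_t$ be its value at $t$. By Lemma 4, $[A,B]_t\le Z(\epsilon)$. If $A\le\gamma T$, where $\gamma$ is a small enough absolute constant, then
$$|[A,B]|\le[A,B]_t\le(CT)^A/A!\le Z(\epsilon)^{1/2},$$
which suffices.

Now let $A>\gamma T$. We use
$$\prod_{i=0}^{L-1}(1+yq^i)=\sum_kq^{\binom k2}[k,L-k]\,y^k.$$
At $q=t$, the ratio of term $k+1$ to term $k$ is $yt^k\langle L-k\rangle/\langle k+1\rangle$, which decreases in $k$. With $y=t^{-A}\langle A+1\rangle/\langle B\rangle$, the term $k=A$ is therefore maximal. Cauchy's inequality gives
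$$|[A,B]|\le(L+1)[A,B]_t\,\max_{\phi\in\mathbb R}\prod_{i=0}^{L-1}\frac{|1+yt^ie^{\mathrm i(\phi-i\theta)}|}{1+yt^i}.$$
Put $m=\lfloor\gamma T\rfloor$. For $A\le i<A+m$ we have $yt^i\asymp1$, so the $i$th factor is at most $\exp(-c(1-\cos(\phi-i\theta)))$. Finally,
$$\sum_{i=A}^{A+m-1}(1-\cos(\phi-i\theta))\ge m-\left|\frac{\sin(m\theta/2)}{\sin(\theta/2)}\right|\ge c\min(m,m^3\theta^2)\ge c\eta^2T.$$
The factor $L+1$ is absorbed using (3). ∎

### Units and mass

A *unit* is a holomorphic function on $D$ that has no zeros and is positive on $D\cap\mathbb R$. Let $\mathcal U$ be the closed convex hull, under locally uniform convergence, of $0$ and the units $H$ with $|H|\le1$. Define the *mass* of a function $F$ by
$$\|F\|=\inf\{m>0:F\in m\,\mathcal U\}\in[0,\infty].$$
Mass is subadditive and submultiplicative, and bounds on it pass to locally uniform limits. A unit has mass at most its supremum. If $\|F\|<\infty$, then $F(\epsilon)\ge0$. For matrices we use the submultiplicative quantity $\|P\|=\max_\sigma\sum_\tau\|P_{\sigma\tau}\|$.

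Put
$$\rho_j=q^{aE(j)+bE(-j)}\frac{[N-Kj,M+Kj]}{[N,M]},\qquad R=\frac GZ=\sum_j(-1)^j\rho_j.$$

**Proposition 8.** *Suppose there is a function $R^*$ such that*
$$R=R^*+O(e^{-cT})\ \text{ on }D,\qquad\|R^*\|\le e^{\Delta},\qquad R^*(\epsilon)\ge e^{-\Delta}.\tag{$*$}$$
*If $K$ is large, then $[q^n]G>0$.*

*Proof.* Let $\Psi(z)=\varphi(z)-\varphi(\epsilon)+n(z-\epsilon)$. Then $\Psi\ge0$ on the real axis, and $|e^\Psi|\le1$ on the line $\operatorname{Re}z=\epsilon$. Define
$$I(H)=\int_{|\theta|\le\eta/2T}e^{\Psi(\epsilon+\mathrm i\theta)}H(\epsilon+\mathrm i\theta)\,d\theta.$$
This is real when $H$ is real on the real axis. We claim that
$$I(H)\ge e^{-22\Delta}\big(H(\epsilon)-e^{-3\Delta}\big)\qquad(H\in\mathcal U).\tag{4}$$

The inequality is affine and continuous in $H$, so it suffices to treat a unit with $|H|\le1$. Put $s=-\log H(\epsilon)$. The function $-\log H$ has nonnegative real part. The Harnack–Carathéodory inequalities give
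$$|H|\le e^{-s/7},\qquad|\log H|\le7s\qquad\text{for }|z-\epsilon|\le3\eta/4T.$$

Let $\Delta'=TK^{-1/7}$, so that $\Delta=o(\Delta')$ and $\Delta'=o(\eta^2T)$. If $s>\Delta'$, then $I(H)\ge-e^{-\Delta'/7}\ge-\frac12e^{-25\Delta}$, which implies (4).

Suppose $s\le\Delta'$, and put $f=\Psi+\log H$. Cauchy's estimates and Lemma 6 give
$$f'(\epsilon)=o(\eta T^2),\qquad f''(z)=(1+o(1))\varphi''(\epsilon)\quad\text{for }|z-\epsilon|\le2\eta/3T.$$
So $f$ has a real critical point $\epsilon_1=\epsilon+o(\eta/T)$, and on this disc
$$f(z)=f(\epsilon_1)+\big(\tfrac12+o(1)\big)\varphi''(\epsilon)(z-\epsilon_1)^2.$$
Deform the path of integration into the two segments joining its endpoints to $\epsilon_1$. These segments make an angle $o(1)$ with the vertical, and $\varphi''(\epsilon)(\eta/T)^2\to\infty$. Hence
$$I(H)=(1+o(1))\sqrt{2\pi/\varphi''(\epsilon)}\;e^{f(\epsilon_1)}\ge e^{-\Delta-7s}.$$
Here we used $f(\epsilon_1)\ge-7s$, the trivial bound $\varphi''(\epsilon)\le L^4$, and (3). This proves (4) when $s\le3\Delta$. It also does so when $s>3\Delta$, because the right side of (4) is then negative.

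Applying (4) to $e^{-\Delta}R^*$ gives $I(R^*)\ge e^{-24\Delta}$. By Cauchy's formula on $|q|=e^{-\epsilon}$, Lemma 7 and (3),
$$\frac{2\pi\,[q^n]G}{Z(\epsilon)e^{n\epsilon}}=I(R^*)+O(e^{-c\eta^2T})>0.\qquad∎$$

It remains to prove $(*)$. We distinguish three ranges:

- *central:* $\epsilon L\le10^{-3}$;
- *middle:* $\epsilon L>10^{-3}$ and $L\le K^{4/5}T$;
- *outer:* $L>K^{4/5}T$.

## 4. Functions of triangular matrices

A *state* is a pair $\sigma=(k,l)$ of nonnegative integers with $|k-l|\le1$. Its *level* is $|\sigma|=k+l$. There are at most two states on each level.

**Lemma 9.** *Let $A=A(z)$ be a matrix indexed by a set of states of level at most $d$, where $1\le d\le3TK^{-1/5}$. Assume:*

- *its diagonal entries are real constants lying in a compact interval $\mathcal I$;*
- *an off-diagonal entry $A_{\sigma\tau}$ vanishes unless $|\tau|<|\sigma|$, and then $\|-A_{\sigma\tau}\|\le d^2C^{|\sigma|-|\tau|}$.*

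*Let $F(X,z)$ be holomorphic for $X$ near $\mathcal I$ and $z\in D$. Suppose that for some $\kappa=O(K^2/T)$,*
$$\|(-\partial_X)^rF(X,\cdot)\|\le\kappa^r\qquad(X\in\mathcal I,\ 0\le r\le d).$$
*Then $\|F(A)\|\le e^{o(\Delta)}$.*

*Proof.* Expand the resolvent in Cauchy's formula for $F(A)$. This expresses $F(A)_{\sigma\tau}$ as a sum over paths $\sigma=\sigma_0,\dots,\sigma_r=\tau$ of strictly decreasing level. Each path contributes
$$\prod_{i=1}^r(-A_{\sigma_{i-1}\sigma_i})\cdot(-1)^rF[A_{\sigma_0\sigma_0},\dots,A_{\sigma_r\sigma_r}],$$
where the bracket is a divided difference. By the Hermite–Genocchi formula, the signed divided difference is $1/r!$ times an average of $(-\partial_X)^rF$ over points of $\mathcal I$.

At most $3^d$ paths start at $\sigma$. Therefore
$$\|F(A)\|\le C^d\max_{r\le d}\frac{(\kappa d^2)^r}{r!}\le\big(C(1+\kappa d)\big)^d\le K^{3d}=e^{o(\Delta)}.\qquad∎$$

We apply the lemma through the fact that $A\mathbf w=X\mathbf w$ implies $F(A)\mathbf w=F(X)\mathbf w$.

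## 5. The middle range

Here $\epsilon\asymp1/T$, and $z=\epsilon(1+O(\eta))$ on $D$. Since $|\partial_z\log(1-q^x)|\le1/\operatorname{Re}z$ for $x>0$, we have uniformly
$$1-q^x=(1-e^{-\epsilon x})(1+O(\eta))\quad(x>0),\qquad|1+q^x|\asymp\max(1,|q|^x)\quad(x\in\mathbb R).\tag{5}$$

Put $p=q^K$, $k_0=\lfloor N/K\rfloor$, $l_0=\lfloor M/K\rfloor$, and $d=k_0+l_0\le TK^{-1/5}$. The pair $(k_0,l_0)$ is a state, because $|N-M|\le K$. Let $\mathbf w(j)$ be the vector, indexed by the states with $k\le k_0$ and $l\le l_0$, whose entries are
$$w_{k,l}(j)=\frac{(p;p)_k(p;p)_l}{(p;p)_{k-j}(p;p)_{l+j}}\quad(-l\le j\le k),\qquad w_{k,l}(j)=0\quad\text{otherwise}.$$
Then $w_{k,l}(0)=1$, and
$$\begin{aligned}(1-p^{k-j})\,w_{k,l}&=(1-p^k)\,w_{k-1,l}\qquad(k\ge l),\\(1-p^{k-j})(1-p^{l+j})\,w_{k,l}&=(1-p^k)(1-p^l)\,w_{k-1,l-1}.\end{aligned}\tag{6}$$
Here and below, terms with coefficient zero are omitted.

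### 5.1. The Gaussian polynomials

Let $N_i$ and $M_i$ be the $i$th non-multiples of $K$ exceeding $N$ and $M$ respectively. Then $|N_i-M_i|\le K$. Separating the multiples of $K$ from the other exponents gives
$$\frac{[N-Kj,M+Kj]}{[N,M]}=w_{k_0,l_0}(j)\prod_{i\ge1}f_i(j),\qquad f_i(j)=\frac{(1-q^{N_i}p^{-j})(1-q^{M_i}p^j)}{(1-q^{N_i})(1-q^{M_i})}.\tag{7}$$

Fix a state $(k,l)$, and put $m=N_i-Kk\ge i$ and $m'=M_i-Kl\ge i$. Suppose $m\le m'$. Expanding the numerator of $f_i$ and using (6), we get
$$\begin{aligned}(1-q^{N_i})(1-q^{M_i})f_i\,w_{k,l}={}&(1-q^m)(1-q^{m'}p^{k+l})\,w_{k,l}\\&+q^m(1-q^{m'-m})(1-p^k)\,w_{k-1,l}\\&+q^{m'}(1-p^k)(1-p^l)\,w_{k-1,l-1}.\end{aligned}$$
If $m<m'$, then $K(k-l)>N_i-M_i\ge-K$, so $k\ge l$. Thus only states occur on the right. If $m>m'$, use the reflected identity.

We obtain $f_i\mathbf w=P_i\mathbf w$, where $P_i$ is triangular and independent of $j$, and its nonzero entries are units. Setting $j=0$ shows that its rows sum to $1$.

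Each off-diagonal entry contains a monomial $q^x$ with $x\ge i$. If $\epsilon x\le4\log K$, then by (5) the entry equals $1+o(1)$ times its value at $\epsilon$. Otherwise the entry is $O(e^{-\epsilon x/2})=O(K^{-1}e^{-\epsilon i/4})$.

In a given row $\sigma$, let $y\in[0,1]$ be the sum at $\epsilon$ of the off-diagonal entries of the first kind. Since the row sums to $1$,
$$\sup_D|(P_i)_{\sigma\sigma}|+\frac12\sum_{\tau\ne\sigma}\sup_D|(P_i)_{\sigma\tau}|\le1-\big(\tfrac12-o(1)\big)y+CK^{-1}e^{-\epsilon i/4}\le1+CK^{-1}e^{-\epsilon i/4}.$$
Any path has at most $d$ off-diagonal steps. So the convergent product $P=P_1P_2\cdots$ satisfies
$$\Big(\prod_if_i\Big)\mathbf w=P\mathbf w,\qquad\|P\|\le2^de^{CT/K}=e^{o(\Delta)}.\tag{8}$$

### 5.2. The quadratic exponents

We construct a matrix $A$ that satisfies the hypotheses of Lemma 9, has nonnegative diagonal, and obeys $E(j)\mathbf w(j)=A\mathbf w(j)$.

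Put $Y_j=p^{-j}+p^{j+1}$ and $W_s=p^{1/2-s}+p^{1/2+s}$, and define
$$t_s(j)=\frac{p^{1/2-s}-p^{1/2+s}}{W_s+Y_j}=\frac{1-p^{2s}}{(1+p^{s-j-1/2})(1+p^{s+j+1/2})}.$$
We claim that
$$E(j)=\sum_{s\ge1}s\big(t_s(0)-t_s(j)\big).\tag{9}$$
Indeed, the function $\psi(s)=(1+p^{s+1/2})^{-1}-(1+p^{s-1/2})^{-1}$ is even, and its sum over $\mathbb Z$ is $1$. Also $t_s(j-1)-t_s(j)=\psi(s-j)-\psi(s+j)$. Hence the first difference of the right side of (9) is
$$\sum_{s\in\mathbb Z}s\,\psi(s-j)=j=E(j)-E(j-1).$$
Both sides of (9) vanish at $j=0$, so (9) follows.

Next, $Y_k-Y_j=p^{-k}(1-p^{k-j})(1-p^{k+1+j})$. By (6), for $k\ge1$,
$$(Y_k-Y_j)\,w_{k,l}=(Y_k-Y_0)(\Pi\mathbf w)_{k,l},$$
where
$$(\Pi\mathbf w)_{k,l}=\frac{p^{k+1-l}(1-p^l)\,w_{k-1,l-1}+(1-p^{k+1-l})\,w_{k-1,l}}{1-p^{k+1}}.$$
Let the rows of $\Pi$ with $k=0$ be zero. By (5), $\|\Pi\|\le C$.

On the support of $w_{k,l}$ we have $Y_j\in\{Y_0,\dots,Y_k\}$, because $Y_j=Y_{-1-j}$ and $l\le k+1$. There, Newton interpolation gives
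$$t_s(j)=\sum_{r=0}^kt_s(k-r)\prod_{i=k-r+1}^k\frac{Y_i-Y_j}{W_s+Y_i}.$$
Inserting this in (9), we obtain
$$E(j)\,w_{k,l}=E(k)\,w_{k,l}-\sum_{r=1}^k\omega_{k,r}(\Pi^r\mathbf w)_{k,l},\tag{10}$$
where
$$\omega_{k,r}=\sum_{s\ge1}s\,t_s(k-r)\prod_{i=k-r+1}^k\frac{Y_i-Y_0}{W_s+Y_i}.$$

By (5), each $t_s(i)$ is a unit of size $O(1)$. For $i\geq1$, so is
$$\frac{Y_i-Y_0}{W_s+Y_i}=\frac{p^{s-i-1/2}(1-p^i)(1-p^{i+1})}{(1+p^{s-i-1/2})(1+p^{s+i+1/2})}.$$
Put $\nu=K\epsilon$. Estimating the factor $i=k$ more carefully gives
$$\|\omega_{k,r}\|\le C^r\min(1,\nu k)^2\sum_{s\ge1}s\min\big(1,e^{-\nu(s-k-1)/2}\big)\le C^r\min(1,\nu k)^2(k+1/\nu)^2\le C^rk^2.$$
Since $\Pi^r$ lowers $k$ by exactly $r$, equation (10) defines the required matrix $A$. Reflection gives a matrix $A'$ with the same properties for $E(-j)$.

### 5.3. Proof of $(*)$ in the middle range

Since $a,b\ge1$ and $a+b\ge K$, we can write $a=a_0+a_1$ and $b=b_0+b_1$ with
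$$a_0,b_0\ge1,\qquad a_0+b_0=K,\qquad a_1,b_1\ge0.$$
Put $\mathcal M=P\,e^{-a_1zA}e^{-b_1zA'}$. Then
$$q^{a_1E(j)+b_1E(-j)}\Big(\prod_if_i(j)\Big)\mathbf w(j)=\mathcal M\mathbf w(j).$$
By (8) and Lemma 9, $\|\mathcal M\|\le e^{o(\Delta)}$. In particular, the entries of $\mathcal M(\epsilon)$ are nonnegative. Setting $j=0$ shows that its rows sum to $1$.

By (7) and (1),
$$R=\sum_{(k,l)}\mathcal M_{(k_0,l_0),(k,l)}\,H_{k,l},$$
where
$$H_{k,l}=\sum_j(-1)^jq^{a_0E(j)+b_0E(-j)}w_{k,l}(j)=\frac{(p;p)_k(p;p)_l}{(p;p)_{k+l}}\,(q^{a_0};p)_k(q^{b_0};p)_l.$$
Each $H_{k,l}$ is a unit. It is at most $1$ at $\epsilon$, so by (5) it is bounded by $C^d$ on $D$.

We use the standard bound
$$(e^{-x};e^{-x})_\infty\ge e^{-\pi^2/(6x)}\qquad(x>0).\tag{11}$$
At $z=\epsilon$ it gives
$$H_{k,l}\ge(1-q)^2(p;p)_\infty^3\ge cT^{-2}e^{-CT/K}\ge e^{-\Delta}.$$
Thus $(*)$ holds with $R^*=R$.

## 6. Sums with nearly Gaussian terms

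The first lemma uses weighted Cauchy estimates in the manner of Nagumo.

**Lemma 10.** *Let $\kappa,J>0$. Let $U$ be holomorphic on $|X|<4J^2$, with $|U'/\kappa-1|\le\frac1{20}$. Then, for $|X|\le J^2$ and $0\le r\le\kappa J^2/20$,*
$$(-\partial_X)^re^{-U}=\kappa^re^{-U}\prod_{i<r}y_i\qquad\text{with }|y_i-1|\le\tfrac12.$$

*Proof.* Rescale so that $J=1$. Put $\delta=\frac1{20}$ and $m=\lfloor\delta\kappa\rfloor$; we may assume $m\ge1$. Differentiation shows that the formula holds with
$$y_r=\frac{U'}\kappa-\frac1\kappa\sum_{i<r}\frac{y_i'}{y_i}.$$
Let $d_i(X)=2-i/m-|X|$. We prove by induction, for $0\le r<m$, that on the disc $d_r>0$,
$$|y_r-1|\le\tfrac12,\qquad|y_r'/y_r|\le d_r^{-1/2}.$$

For $i<r$, Cauchy's estimate on a circle of radius $d_i/2$ gives $|(y_i'/y_i)'|\le3d_i^{-3/2}$. Since $d_i=d_r+(r-i)/m$,
$$\sum_{i<r}d_i^{-1/2}\le2m,\qquad\sum_{i<r}d_i^{-3/2}\le2m\,d_r^{-1/2}.$$
Also $|U''/\kappa|\le\delta/2\le\delta d_r^{-1/2}$ on this disc. Therefore $|y_r-1|\le3\delta$ and $|y_r'|\le7\delta d_r^{-1/2}$, which closes the induction. ∎

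**Lemma 11.** *Let $\kappa,J>0$ and let $\ell\ge1$ be an integer. Let $\lambda(z)$, $\mu(z)$ and $U(X,z)$ be holomorphic for $z\in D$ and $|X|<4J^2$, and real for real arguments. Put*
$$\tilde\rho_j=\exp\big(-\lambda E(j)-\mu E(-j)+U(\xi^2)-U((j-\xi)^2)\big).$$
*Assume that, on $D$:*

1. *$\rho_j=\tilde\rho_j+O(e^{-cT})$ for $|j|\le\ell+1$, and $\rho_j=O(e^{-cT})$ for $|j|>\ell$;*
2. *$|\partial_XU/\kappa-1|\le\frac1{20}$, $\ \ell+2\le J$, $\ 2\ell+1\le\kappa J^2/20$, and $\ell\le TK^{-1/5}$;*
3. *$\lambda/\lambda(\epsilon)$ and $\mu/\mu(\epsilon)$ are within $\frac14$ of $1$, and $\kappa,\lambda,\mu=O(K^2/T)$;*
4. *$\lambda(\epsilon)\ge c/T$ and $\mu(\epsilon)\ell^2\ge cT$.*

*Then $(*)$ holds.*

*Proof.* Put $\mu_0=\mu(\epsilon)/2$. By conditions 2 and 4, $\mu_0\ell\to\infty$ and $1/\mu_0=O(TK^{-2/5})$. For each state define
$$v_{k,l}(j)=\frac{k!\,l!}{(k-j)!\,(l+j)!}\quad(-l\le j\le k),\qquad v_{k,l}(j)=0\quad\text{otherwise}.$$

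*Step 1: expanding a Gaussian.* With $t=e^{-\mu_0}$, the triple product identity reads
$$\sum_jt^{E(-j)}y^j=(t;t)_\infty(1+y)\prod_{i\ge1}\Big((1-t^i)^2+t^i\frac{(1+y)^2}y\Big).$$
Expanding in powers of $(1+y)^2/y$ gives
$$e^{-\mu_0E(-j)}=\sum_{l\ge0}\pi_l\,v_{l+1,l}(j),\qquad\pi_l\ge0,\quad\sum_l\pi_l=1,\quad\pi_0=(t;t)_\infty^3.\tag{12}$$
By (11), $\pi_0=e^{-o(\Delta)}$. Taking $j=l+1$ in (12) gives $\pi_l\le2^{2l+1}e^{-\mu_0l^2/2}$. Hence $\sum_{l>\ell}\pi_l=O(e^{-cT})$.

For $|j|\le\ell+1$, put $\Phi(j)=e^{\mu_0E(-j)}\tilde\rho_j$. The functions $\lambda$, $\mu-\mu_0$ and $\partial_XU$ have positive real parts, so $|\Phi(j)|\le1$. Define
$$R^*=\sum_{l=0}^\ell\pi_l\sum_j(-1)^j\Phi(j)\,v_{l+1,l}(j).$$
We have $0\le v_{l+1,l}\le1$, and at most $L+1$ of the $\rho_j$ are nonzero. So condition 1, (12) and (3) give $R=R^*+O(e^{-cT})$.

*Step 2: the mass.* Let $\mathbf v(j)$ be the vector of the $v_{k,l}(j)$ with $k\le\ell+1$ and $l\le\ell$. Fix a real $\zeta$ with $|\zeta|\le\frac12$. If $k-l\ge2\zeta$, then
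$$(j-\zeta)^2v_{k,l}=(k-\zeta)^2v_{k,l}-kl\,v_{k-1,l-1}-k(k-l-2\zeta)\,v_{k-1,l}.$$
The last term occurs only if $k\ge l$. If $k-l<2\zeta$, use the reflected identity.

Thus $(j-\zeta)^2\mathbf v=A_\zeta\mathbf v$, where $A_\zeta$ satisfies the hypotheses of Lemma 9 with $d=2\ell+1$ and $\mathcal I=[\zeta^2,J^2]$. Since $2E(\pm j)=(j\pm\frac12)^2-\frac14$, we also get such matrices for $E(\pm j)$, with nonnegative diagonals.

Apply Lemma 9 to the three functions
$$e^{-\lambda X},\qquad e^{-(\mu-\mu_0)X},\qquad e^{U(\xi^2)-U(X)},$$
using the matrices for $E(j)$, $E(-j)$ and $(j-\xi)^2$ respectively. For the third function, Lemma 10 shows that the signed $r$th derivative is a unit of size at most $(2\kappa)^r$. We obtain $\Phi(j)\mathbf v(j)=\mathcal M\mathbf v(j)$ with $\|\mathcal M\|\le e^{o(\Delta)}$.

The sum $\sum_j(-1)^jv_\sigma(j)$ equals $1$ for $\sigma=(0,0)$, and $0$ otherwise. Hence
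$$R^*=\sum_{l\le\ell}\pi_l\,\mathcal M_{(l+1,l),(0,0)},\qquad\|R^*\|\le e^{o(\Delta)}.$$

*Step 3: the lower bound.* Every term of the last sum is nonnegative at $\epsilon$. The term $l=0$ equals $\pi_0(1-\tilde\rho_1)$. So
$$R^*(\epsilon)\ge\pi_0\big(1-e^{-\lambda(\epsilon)}\big)\ge e^{-\Delta}.\qquad∎$$

## 7. The outer and central ranges

### 7.1. The outer range

Here $T=1/\epsilon$, $\epsilon L>K^{4/5}$, and $z=\epsilon(1+O(\eta))$. By reflection, assume $b\ge K/2$. For complex $|x|\le L/4$, define
$$V(x^2)=-\sum_{i\ge1}\Big(\log(1-q^{L/2+i+x})+\log(1-q^{L/2+i-x})\Big).$$
This is holomorphic in $x^2$ and $z$, and it is $O(Te^{-\epsilon L/5})$. For $|x_j|\le L/4$,
$$\rho_j=q^{aE(j)+bE(-j)}e^{V(x_0^2)-V(x_j^2)}.$$

We apply Lemma 11 with
$$\kappa=\epsilon/10,\qquad J=TK^{-1/5}/16,\qquad\ell=\lceil TK^{-9/20}\rceil,$$
$$U(X)=V(K^2X)+\kappa X,\qquad\lambda=az-\kappa h/K,\qquad\mu=bz-\kappa h'/K.$$
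By (2), $\rho_j=\tilde\rho_j$ for $|j|\le\ell+1$. By (3), $TK^{-9/20}\to\infty$.

If $|X|<4J^2$, then $|K^2X|<(L/8)^2$. Cauchy's estimate gives
$$\partial_XV(K^2X)=O\big(K^2TL^{-2}e^{-\epsilon L/5}\big)=o(\kappa).$$
Also $\kappa J^2\asymp TK^{-2/5}$, which is of larger order than $\ell$. This proves condition 2.

Conditions 3 and 4 follow from $a,b\le2K^2$ and from
$$\lambda(\epsilon)\ge\tfrac45a\epsilon\ge\tfrac45\epsilon,\qquad\mu(\epsilon)\ge\tfrac45b\epsilon\ge\tfrac25K\epsilon.$$

Finally, $|\log|(q;q)_m||\le CT$ on $D$ for every $m\ge0$. So for $|j|>\ell$,
$$|\rho_j|\le e^{CT}|q|^{b\ell^2/2}\le\exp(CT-cTK^{1/10}).$$
This completes condition 1, and $(*)$ follows.

### 7.2. The central range

Here $T=L$, and $|z|L\le2\cdot10^{-3}$ on $D$. Since $a,b\ge1$, we have $h,h'\ge1$. By reflection, assume $1\le h\le K\le h'$. Put
$$\hat a=a-Kh/2,\qquad\hat b=b-Kh'/2,\qquad\{y\}=ye^{g(yz)},\qquad\{m\}!=\{1\}\{2\}\cdots\{m\}.$$
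Then $|\hat a|\le Kh/2$ and $|\hat b|\le Kh'/2$. By (2), the nonzero terms are
$$\rho_j=q^{\hat aE(j)+\hat bE(-j)}\frac{\{N\}!\,\{M\}!}{\{L/2-x_j\}!\,\{L/2+x_j\}!}.\tag{13}$$

For $0<y\le L$ we have $\frac d{dy}\log|\{y\}|\ge3/(4L)$. So when $x\ge0$ is increased by $1$, the quantity $\log|\{L/2-x\}!\{L/2+x\}!|$ increases by at least $3(2x+1)/(4L)$. The power of $q$ in (13) has modulus at most $\exp(|z|(x_j^2-x_0^2)/2)$. Therefore
$$|\rho_j|\le\exp\Big(-\frac{x_j^2-x_0^2}{2L}\Big)\le\exp\Big(-\frac{KE(j)+K^2E(-j)}{2L}\Big).\tag{14}$$

**Case $L\le K^{3/2}$.** By (14),
$$|R-1|\le e^{-1/(2\sqrt K)}+O(e^{-\sqrt K/2})\le1-\tfrac14K^{-1/2}.$$
So $R$ is itself a unit, and $(*)$ holds with $R^*=R$.

**Case $L>K^{3/2}$.** Let $F_s$ be the polynomial with $F_s(m)=1^{2s}+\dots+m^{2s}$. The Bernoulli numbers satisfy $|B_i|\le i!$. So Faulhaber's formula gives $|F_s(y)|\le(3L)^{2s+1}$ for $s\le L$ and complex $|y|\le L$. Put
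$$\Sigma(y)=\sum_{s=1}^Lg_sz^{2s}F_s(y).$$
Then $|\Sigma(y)|\le2\cdot10^{-4}L$ for $|y|\le L$. For integers $0\le m\le L$,
$$\{m\}!=m!\exp\big(\Sigma(m)+O(e^{-L})\big).\tag{15}$$

For $|x|\le L/2$, define
$$V(x^2)=\sum_\pm\big(\log\Gamma(L/2+1\pm x)+\Sigma(L/2\pm x)\big).$$
Let $|x|\le2\cdot10^{-3}L$, and differentiate with respect to $x^2$. The gamma functions contribute $\sum_{i\ge1}((L/2+i)^2-x^2)^{-1}$, which is within $1/(100L)$ of $2/L$ for large $K$. By Cauchy's estimate, the $\Sigma$ terms contribute at most $1/(100L)$ in modulus. Hence $|LV'-2|\le\frac1{20}$.

We apply Lemma 11 with
$$\kappa=K^2/L,\qquad J=10^{-3}L/K,\qquad\ell=\lfloor J/2\rfloor,$$
$$U(X)=V(K^2X)-\kappa X,\qquad\lambda=Kh/L+\hat az,\qquad\mu=Kh'/L+\hat bz.$$
Condition 1 follows from (2) and (13)–(15). Condition 2 follows from the bound on $V'$, since $J\to\infty$ and $\kappa J^2=10^{-6}L$. Conditions 3 and 4 hold because $\lambda$ and $\mu$ differ from $Kh/L$ and $Kh'/L$ by relative errors of at most $10^{-3}$.

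So $(*)$ holds in all three ranges. By Proposition 8, this proves Proposition 5, and with it Theorem 1. ∎

## 8. Proof of Theorem 3

We first prove positivity for sums of the kind studied by Burge [10] and Warnaar [15]. The argument is a recurrence proof in the tradition of [3].

**Proposition 12.** *Let $A_1,B_1,A_2,B_2$ be integers, and put $x=A_2-A_1$ and $y=B_1-B_2$. Suppose that $|x|\le u$ and $|y|\le v$. Let $a\in S(u-x,v-y)$ and $b\in S(u+x,v+y)$, with $a+b-2uv$ small. Then*
$$F=\sum_j(-1)^jq^{aE(j)+bE(-j)}\,[A_1+uj,B_1-vj]\,[A_2-uj,B_2+vj]\succeq0.$$

*Proof.* We encode the hypotheses by two piles of tokens. The left pile has $u-x$ red and $v-y$ blue tokens. The right pile has $u+x$ red and $v+y$ blue tokens. Each token is *empty*, with value $0$, or *full*, with value $v$ if red and $u$ if blue. The hypotheses say that the piles can be given total values $a$ and $b$ respectively.

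We induct on $A_1+B_1+A_2+B_2$. If this sum is negative, then $F=0$. If the left pile has no tokens, then $x=u$, $y=v$ and $a=0$, so the terms $j$ and $1-j$ cancel. Likewise $F=0$ if the right pile has no tokens. So assume that both piles contain tokens.

A *good pair* consists of a red and a blue token in different piles, exactly one of which is full.

*Claim: the tokens can be filled so that the totals are still $a$ and $b$ and a good pair exists.*

Suppose there is no good pair. Some red and some blue token lie in different piles, so they are both empty or both full. Exchanging "full" and "empty" everywhere negates $a+b-2uv$ and does not affect the claim. So assume both tokens are empty. Call the pile of the red one I, and the other pile II.

All red tokens in I and all blue tokens in II are then empty. Let I contain $r$ red and $w$ blue tokens, with $s$ of the blue ones full. Let II contain $t$ full red tokens. Then $a+b=us+vt$. Either of the following operations preserves the totals and creates a good pair.

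- (A) If $r\ge u$ and $s\ge v$, fill $u$ red tokens and empty $v$ blue tokens in I.
- (B) If $t\ge u$ and $w\le v$, empty $u$ red tokens and fill $v$ blue tokens in II.

As there is no good pair, $t>0$ forces $w=s$, and $s>0$ forces $t=2u-r$. There are three cases.

- If $s=0$, smallness of $v(2u-t)$ gives $t\ge u$. Then $w=0$, and (B) applies.
- If $t=0$, smallness of $u(2v-s)$ gives $s\ge v$. Then $r=2u$, and (A) applies.
- If $s,t>0$, then $a+b-2uv=u(w-v)+v(u-r)$. Smallness gives $(w-v)(u-r)\le0$, so (A) or (B) applies.

This proves the claim.

For integers $(A,B)\ne(0,0)$ we have the two $q$-Pascal rules
$$[A,B]=[A-1,B]+q^A[A,B-1]=q^B[A-1,B]+[A,B-1].$$
Applying either rule to either factor of the summand splits $F$ into monomial multiples of two sums of the same form. Their parameters are as follows.

| Factor, rule | First sum | Second sum | Tokens needed (left; right) |
|---|---|---|---|
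| 1, 1 | $A_1-1;\ a,\ b$ | $B_1-1;\ a+u,\ b-u$ | empty red; full blue |
| 1, 2 | $A_1-1;\ a-v,\ b+v$ | $B_1-1;\ a,\ b$ | full red; empty blue |
| 2, 1 | $A_2-1;\ a,\ b$ | $B_2-1;\ a-u,\ b+u$ | full blue; empty red |
| 2, 2 | $A_2-1;\ a+v,\ b-v$ | $B_2-1;\ a,\ b$ | empty blue; full red |

Choose the row that matches a good pair. Each of the two new sums corresponds to moving one token of the pair to the other pile. So both satisfy the hypotheses, and both are nonnegative by induction.

The splitting leaves a remainder when the chosen factor is $[0,0]$ for some $j$. If $j\ne0$, the bounds $|x|\le u$ and $|y|\le v$ force a negative entry in the other factor, so the remainder vanishes. If $j=0$, the remainder is a Gaussian polynomial with a plus sign. Hence $F\succeq0$. ∎

*Proof of Theorem 3.* Put $a=\alpha K$ and $b=\beta K$. The hypotheses imply $0\le a\le Kh$ and $0\le b\le Kh'$. If $\min(N,M)<K$, then $G$ has at most two terms, and Lemma 4 applies. So let $N,M\ge K$.

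The $q$-Vandermonde sum gives
$$[N-Kj,M+Kj]=\sum q^{(A_1+uj)(A_2-uj)}\,[A_1+uj,B_1-vj]\,[A_2-uj,B_2+vj],$$
where the sum is over integers with $A_2-A_1=x$, $B_1+A_2=N$ and $A_1+B_2=M$. Both sides vanish if $N-Kj<0$ or $M+Kj<0$. Otherwise the identity requires
$$-(M+Kj)\le x-2uj\le N-Kj.$$
For $j=0$ this holds because $N,M\ge K$. For $j\ne0$ it follows from $|x|\le u$, $|y|\le v$ and $N-M=x+y$.

In each term $B_1-B_2=y$, and
$$(A_1+uj)(A_2-uj)=A_1A_2-u(u-x)E(j)-u(u+x)E(-j).$$
Therefore $G=\sum q^{A_1A_2}F$, where each $F$ is a sum as in Proposition 12, with parameters $a-u(u-x)$ and $b-u(u+x)$. These two parameters sum to $2uv+(a+b-2uK)$, so Proposition 12 applies. This proves the first assertion.

For the second assertion, take $x=y=0$, and note that every integer $d$ with $|d|<K$ is small. It remains to show that $uv+d\in S(u,v)$ when $d$ is small and $\gcd(u,v)=1$.

Write $|d|=us+vt$ with $1\le s\le v$. Smallness and $|d|\ge0$ give $-u\le t\le0$. Hence
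$$uv-|d|=u(v-s)+v(-t)\in S(u,v).$$
Since $S(u,v)$ is symmetric about $uv$, the proof is complete. ∎
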